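\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{cor}[theo]{Corollary}

\begin{document}

\title[Ill-posedness of the Boltzmann equation for a mixture]
{On the ill-posedness of the spatially homogeneous Boltzmann equation for a mixture with very soft potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finite energy and entropy do not ensure uniqueness for the spatially homogeneous Boltzmann equation of a binary mixture in dimension three. The particles interact through an exact inverse power force $1/r^s$, without angular cutoff, for any $s\in(13/5,3)$ and suitable masses and charges. Uniqueness thus fails for exponents arbitrarily close to the value $s=3$ at which the theorem of Fournier and Mouhot stops.

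\noindent The solutions conserve mass, momentum and energy and dissipate entropy. Their common initial datum has compact support, is smooth away from one point, and may be taken in any supercritical Lebesgue space. The proof follows an instability through an infinite sequence of velocity scales. The case of a gas with a single species is not settled here.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Boltzmann equation for a mixture}
Consider a spatially homogeneous gas in dimension $3$, made of two species with masses $m_1=1$ and $m_2=M\ge1$. For $z\in\R^3$, $\theta\in(0,\pi]$ and a unit vector $\xi\perp z$, put
$$z'=\cos\theta\,z+\sin\theta\,|z|\,\xi,$$
and let $d\xi$ be the uniform probability on the circle of such $\xi$. A particle of species $i$ and velocity $v$ meets particles of species $j$ and velocity $w$ at rate $c_{ij}|z|^\gamma\beta(d\theta)d\xi$, where $z=v-w$ and $c_{ij}=c_{ji}$. Its velocity then becomes $v+\frac{m_j}{m_i+m_j}(z'-z)$.

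Let $f_t$ and $g_t$ be the \emph{mass} densities of the light and of the heavy species. Set $\e=1/(1+M)$ and
$$A_a\vp(v,w)=\frac{|z|^\gamma}{a}\int\beta(d\theta)\int d\xi\,\big[\vp(v+a(z'-z))-\vp(v)\big].$$
With a suitable unit of time, the Boltzmann equation reads
\begin{equation}\label{be}
\begin{aligned}
\frac d{dt}\int\vp f_t&=\iint f_t(v)\big[g_t(w)A_{1-\e}\vp(v,w)+\kappa_1f_t(w)A_{1/2}\vp(v,w)\big]\,dv\,dw,\\
\frac d{dt}\int\vp g_t&=\iint g_t(v)\big[f_t(w)A_{\e}\vp(v,w)+\kappa_2\,g_t(w)A_{1/2}\vp(v,w)\big]\,dv\,dw,
\end{aligned}
\end{equation}
where
\begin{equation}\label{kappa}
\kappa_1=\frac{(1+M)c_{11}}{2c_{12}},\qquad \kappa_2=\frac{(1+M)c_{22}}{2Mc_{12}}.
\end{equation}
Formally, the two masses, the momentum $\int v(f+g)$ and the energy $\int|v|^2(f+g)$ are constant, and the entropy
$$H(f,g)=\int f\log f+\frac1M\int g\log g$$
is nonincreasing.

\subsection{Assumptions on the collision kernel}
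The measure $\beta$ on $(0,\pi]$ is supposed to charge $(0,\pi)$, and is normalized by $\int(1-\cos\theta)\beta(d\theta)=1$. We assume that
\begin{equation}\tag{\bf A1}
-3/2<\gamma<-1,
\end{equation}
\begin{equation}\tag{\bf A2}
\int\theta^\nu\beta(d\theta)<\infty\quad\text{for some }\nu\in(1,-\gamma).
\end{equation}

Suppose that the species $i$ and $j$ repel each other with the force $q_iq_j/r^s$. Then, up to a factor depending only on $s$,
\begin{equation}\label{ipl}
\gamma=\frac{s-5}{s-1},\qquad\beta(d\theta)\sim\theta^{-1-\nu_s}d\theta\ \text{ at }0,\qquad
c_{ij}=\Big(q_iq_j\frac{m_i+m_j}{m_im_j}\Big)^{\nu_s},
\end{equation}
with $\nu_s=2/(s-1)$. Hence {\bf(A1-A2)} hold for $s\in(13/5,3)$, with any $\nu\in(\nu_s,-\gamma)$.

\subsection{Goals, known results and difficulties}
We ask whether the physical bounds, namely finite mass, energy and entropy, suffice to determine the solution.

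For a single gas without cutoff, uniqueness was first obtained for Maxwellian molecules, by Tanaka \cite{T} and Toscani--Villani \cite{TV}. Desvillettes--Mouhot \cite{DM} treated $s>3$ for data in Sobolev spaces. Fournier--Mouhot \cite{FM} removed the regularity assumption: for $3<s<5$ they need only finite energy and entropy, and one more moment when $s$ is close to $3$. See also Xu \cite{X} for this range and Heydecker \cite{He} for hard potentials.

For very soft potentials, $2<s<3$, the picture is different.
\begin{itemize}
\item Solutions exist for all data with finite energy and entropy, by Villani \cite{V}.
\item Smooth solutions do not blow up, by Imbert--Silvestre--Villani \cite{ISV}.
\item Uniqueness is known under an integrability condition on the solution, by Fournier--Gu\'erin \cite{FG}. Dong--Guo--Ji \cite{DGJ} recently proved it for data in a weighted Sobolev space which, up to a logarithm, has the scaling of the critical space $L^{3/(3+\gamma+\nu_s)}$.
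\end{itemize}
For mixtures, we refer to Duong--He \cite{DH} on the Fisher information and to Caja-Lopez \cite{CL} on conditional uniqueness for the Landau system.

These results leave open whether the restriction $s>3$ in \cite{FM} comes from the method or from the equation. The counterexamples of Wennberg \cite{W} and Lu--Wennberg \cite{LW} have increasing energy. Recent constructions concern the isotropic Landau model \cite{GGN} and the spatially inhomogeneous hard sphere gas \cite{O}. We know of no earlier example of two conservative, entropy dissipating solutions, with the same datum, of a homogeneous Boltzmann equation with a physical kernel.

We give such an example for a mixture, for every $s\in(13/5,3)$. It rests on the classical description of collisions between disparate masses, see Degond--Lucquin-Desreux \cite{DL}: heavy particles undergo friction with almost no diffusion. As soon as $\gamma<-1$, the friction field may have saddle points, and these amplify small perturbations by an arbitrarily large factor.

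The idea that an instability repeated at all scales destroys uniqueness comes from fluid mechanics, see Jia--\v Sver\'ak \cite{JS}, Albritton--Bru\'e--Colombo \cite{ABC} and, for a cascade through separated scales, Palasek \cite{P}. Here there is no external force and no spectral analysis. The main difficulty is that, at any positive time, the smallest scales are in a fully nonlinear state about which we know almost nothing, while the friction kernel is singular. We control close encounters by the entropy dissipation, as in \cite{V}, and we choose a geometry in which they are rare near the saddle points.

\subsection{Notation}
We write $\la f,\vp\ra=\int f\vp$ and $\la v\ra=(1+|v|^2)^{1/2}$. We denote by $\Pi$ the plane $\{v_1=0\}$. The words \emph{even} and \emph{odd} refer to the reflection across $\Pi$. We set
$$p=\gamma+2\in(1/2,1),\qquad b_0=-\gamma-\nu\in(0,1/2),\qquad k(z)=-|z|^\gamma z,\qquad\mu_t=f_t+g_t.$$
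For a light velocity $v$ and a heavy velocity $w$, let $V=\e v+(1-\e)w$. After a collision the velocities are $v'=V+(1-\e)z'$ and $w'=V-\e z'$. With $F=f_s(v)g_s(w)$ and $F'=f_s(v')g_s(w')$, we put
$$\cI(t)=\int_0^tds\iint dv\,dw\,|z|^\gamma\int\beta(d\theta)\int d\xi\,\big(\sqrt{F'}-\sqrt F\big)^2 .$$
This is a lower bound for the entropy produced by collisions between the two species.

\section{Main results}

We work with the following solutions, which are those of \cite{V} adapted to \eqref{be}.

\begin{defin}\label{sol}
A weak solution is a narrowly continuous family $(f_t,g_t)_{t\ge0}$ of pairs of nonnegative integrable functions with finite energy, such that:
\begin{itemize}
\item[(i)] the two masses, the momentum and the energy are conserved;
\item[(ii)] $H(f_t,g_t)+\cI(t)\le H(f_0,g_0)<\infty$ for all $t$;
\item[(iii)] \eqref{be} holds in time-integrated form for every $\vp\in C^2$ with bounded first and second derivatives. The integrals are limits, as $\delta\to0$, of integrals over $\{|v-w|>\delta\}$.
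\end{itemize}
\end{defin}

The limits in (iii) exist because of (ii), see Lemma \ref{close}. Our main result says that a vanishing asymmetry in smooth data produces an asymmetry of fixed size, in an arbitrarily short time.

\begin{theo}\label{main}
Assume {\bf(A1-A2)} and let $1<q<3/(3+\gamma+\nu)$. There exist
\begin{itemize}
\item nonnegative even functions $f_0,g_0\in L^q$, supported in $B(0,6)$ and smooth outside the origin,
\item nonnegative $f_0^N,g_0^N\in C_c^\infty(B(0,6))$ converging to $f_0,g_0$ in $L^q$,
\item odd functions $\vp_n\in C_c^\infty$, times $T_n\to0$ and a number $\e_0>0$,
\end{itemize}
with the following property. If $\e\in(0,\e_0]$ and $\kappa_1,\kappa_2\in[0,\e_0]$, then every weak solution $(f^N,g^N)$ starting from $(f_0^N,g_0^N)$ satisfies
\begin{equation}\label{asym}
\sup_{t\in[0,T_n]}\la g_t^N,\vp_n\ra\ge1\qquad\text{for all }0\le n\le N.
\end{equation}
\end{theo}

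Let us describe the mechanism. The datum is a sum of rescaled copies of one configuration, which we call stages. Each stage has three light clusters and a small heavy packet. The friction exerted by the clusters has a saddle point on $\Pi$, where the packet is placed, and a well on each side of $\Pi$. Smaller stages evolve faster. Suppose that one packet has fallen into its right well. From there it scatters the light particles of its own stage and produces a shear stress of a definite sign. This stress pushes the next, larger packet slightly to the right. The saddle amplifies the push, and that packet falls into its right well in turn.

Letting $N\to\infty$ gives non-uniqueness.

\begin{cor}\label{nonu}
In the setting of Theorem \ref{main}, the following holds.
\begin{itemize}
\item[(i)] There are two weak solutions starting from $(f_0,g_0)$ which do not coincide on any interval $[0,t]$, $t>0$.
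\item[(ii)] Fix $t>0$ and choose any weak solution for each nonnegative datum in $C_c^\infty(B(0,6))^2$. The resulting map has no extension to $(f_0,g_0)$ which is continuous from $L^q$ to $C([0,t],\mathcal D')$.
\end{itemize}
\end{cor}

By (ii), a more restrictive notion of solution cannot restore well-posedness. We finally specialize to inverse power laws.

\begin{cor}\label{phys}
Let $s\in(13/5,3)$, $1<q<3/(3+\gamma+\nu_s)$ and $(s-1)/2<a<1$. Consider two species with masses $1$ and $M$ and charges $q_1=1$ and $q_2=M^a$, interacting through the forces $q_iq_j/r^s$. For all large $M$, there is a compactly supported datum in $L^q$, hence of finite energy and entropy, for which the conclusions of Corollary \ref{nonu} hold.
\end{cor}

The upper bound on $s$ is the threshold of \cite{FM}, and the upper bound on $q$ is the critical exponent of \cite{DGJ}. The result has two limitations. It uses a large mass ratio and a dominant interaction between unlike particles, so it does not decide the question for a single gas. Also, the bound $s>13/5$ is needed in our estimate of close encounters, and we prove nothing for $s\le13/5$.

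Section \ref{gen} contains estimates valid for all weak solutions. The data are built in Section \ref{data}. Theorem \ref{main} is proved in Section \ref{casc} and the corollaries in Section \ref{appl}.

\section{The general inequalities}\label{gen}

Throughout, $\kappa_1,\kappa_2\le1$. We fix exponents
$$3-3/q<D<b<b_0,$$
and we note that $D+\gamma+1<0$, that is $D+p<1$. We set
$$\omega(v)=\la v\ra^{-b},\qquad\Omega=\la v\ra^{-b_0}\la w\ra^{-b_0},\qquad
\|\vp\|=\max_{0\le j\le3}\sup_v\,\la v\ra^{j-1/4}|\nabla^j\vp(v)|.$$
For a weak solution, let $m_t=\sup_{s\le t}\la\mu_s,\omega\ra$.

With $\Delta=z'-z$, we have $|\Delta|\le\theta|z|$, $\iint\Delta\,\beta(d\theta)d\xi=-z$ and $\iint|\Delta|^2\beta(d\theta)d\xi=2|z|^2$. Therefore $A_a\vp(v,w)=k(v-w)\cdot\nabla\vp(v)+R_a\vp(v,w)$, where
\begin{equation}\label{Ra}
R_a\vp=a|z|^\gamma\int\beta(d\theta)\int d\xi\int_0^1(1-x)\,\Delta\cdot\nabla^2\vp(v+xa\Delta)\Delta\,dx .
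\end{equation}
For small $\e,\kappa_1,\kappa_2$, the total density $\mu$ will be governed by the kernel
\begin{align*}
K_\vp(v,w)&=A_1\vp(v,w)+k(w-v)\cdot\nabla\vp(w)\\
&=R_1\vp(v,w)+k(z)\cdot\big(\nabla\vp(v)-\nabla\vp(w)\big).
\end{align*}

\begin{lem}\label{kern}
Let $\|\vp\|\le1$ and $a\in(0,1]$.
\begin{itemize}
\item[(i)] $|R_a\vp|\le Ca^{\nu-1}\Omega$ and $|k(z)\cdot(\nabla\vp(v)-\nabla\vp(w))|\le C\Omega$.
\item[(ii)] If $|z|\ge\la w\ra/8$, then $|k(z)||\nabla\vp(w)|\le C\Omega$. If $|z|\le\la w\ra/2$, then $|z|^p\la w\ra^{-3/2}\le C\Omega$.
\item[(iii)] For $R\ge1$, $K_\vp$ is $p$-H\"older on $\{|v|,|w|\le R\}$, with constant $CR$.
\item[(iv)] $|R_{1-\e}\vp-R_1\vp|/(\omega(v)\omega(w))\to0$ as $\e\to0$, uniformly in $v,w,\vp$.
\end{itemize}
\end{lem}

\begin{proof}
If $|z|\ge\la w\ra/8$, then $\la v\ra+\la w\ra\le C|z|$. Since $\gamma+1<-b_0$, both $|k(z)||\nabla\vp(v)|$ and $|k(z)||\nabla\vp(w)|$ are at most $C\Omega$. If $|z|\le\la w\ra/2$, then $\la v\ra$ and $\la w\ra$ are comparable, and $\gamma+1/2\le-2b_0$. This gives (ii) and the second bound in (i).

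For $e\in[1,2]$, distinguishing the cases $|h|\le\la v\ra/2$ and $|h|>\la v\ra/2$, we get
$$|\vp(v+h)-\vp(v)-h\cdot\nabla\vp(v)|\le C\la v\ra^{1/4}(|h|/\la v\ra)^e .$$
Take $h=a\Delta$, with $e=2$ if $|z|\le\la v\ra$ and $e=\nu$ otherwise. In both cases $|R_a\vp|\le Ca^{\nu-1}\la v\ra^{1/4-\nu}\la w\ra^{-b_0}$, which completes (i).

For two vectors $z,\tilde z$, the two circles of $\xi$ can be matched by a rotation so that $|\Delta-\tilde\Delta|\le C\theta|z-\tilde z|$. This is Tanaka's lemma, see \cite[Lemma 3.1]{FM}. By \eqref{Ra}, $|K_\vp|\le C|z|^p$, and off the diagonal $K_\vp$ has local Lipschitz constant at most $C(|z|^{p-1}+|z|^p)$. This implies (iii).

Finally, $|R_{1-\e}\vp-R_1\vp|\le C\e(|z|^p+|z|^{p+1})$ by \eqref{Ra}. Together with (i) and $b<b_0$, this gives (iv).
\end{proof}

The only singular term in \eqref{be} is the friction between close particles of different species. For $\delta\in(0,\infty]$, let $\cN_\delta=\{|z|<\min(\delta,\la V\ra/4)\}$. We have $|z|\le\la w\ra/2$ on $\cN_\infty$, and $|z|\ge\la w\ra/8$ outside $\cN_\infty$.

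\begin{lem}\label{close}
Let $\cI(t)<\infty$, $0\le t'\le t$ and $\sup_s\|\psi_s\|\le L$. Then
\begin{multline*}
\Big|\int_{t'}^t\!\iint_{\cN_\delta}F\,k(z)\cdot\nabla\psi_s(w)\Big|
\le C\Big(\cI(t)\int_0^t\!\iint_{\cN_\delta}F|z|^p|\nabla\psi_s(w)|^2\Big)^{1/2}\\
+C\e L\big(m_t^2t+m_t\sqrt{t\,\cI(t)}\big),
\end{multline*}
and the integral on the left exists as a principal value.
\end{lem}

\begin{proof}
Put $h=\nabla\psi_s(V)\mathbf 1_{\cN_\delta}\mathbf 1_{|z|>\delta'}$, which is unchanged by a collision. The exchange of pre- and post-collisional variables preserves $dv\,dw\,\beta(d\theta)d\xi$. We apply it with $\beta$ restricted to $\{\theta>\theta_0\}$ and let $\theta_0\to0$. This gives
$$\int F\,k(z)\cdot h=-\frac12\int|z|^\gamma(F'-F)\,\Delta\cdot h .$$
Write $F'-F=(\sqrt{F'}-\sqrt F)(\sqrt{F'}+\sqrt F)$. By the Cauchy--Schwarz inequality, the right side is at most $(2\,\cI(t)\int F|z|^p|h|^2)^{1/2}$ in absolute value. This allows us to let $\delta'\to0$.

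On $\cN_\infty$ we have $|\nabla\psi_s(V)-\nabla\psi_s(w)|\le C\e L|z|\la w\ra^{-7/4}$. By Lemma \ref{kern}(ii), replacing $V$ by $w$ on both sides costs at most the last term of the statement.
\end{proof}

The same bound shows, by taking Riemann sums, that \eqref{be} extends to test functions which are $C^1$ in time.

\begin{prop}\label{ineq}
There is a number $\e_*$, tending to $0$ with $(\e,\kappa_1,\kappa_2)$, such that for every weak solution, all $t'\le t$, and all $\vp,\psi$ with $\|\vp\|\le L$ and $\sup_s\|\psi_s\|\le L$,
\begin{gather}
\Big|\la\mu_t-\mu_0,\vp\ra-\int_0^t\!\iint F\,K_\vp\Big|\le\e_*Lm_t^2t,\label{tot}\\
\Big|\la g_t,\psi_t\ra-\la g_{t'},\psi_{t'}\ra-\int_{t'}^t\!\la g_s,\partial_s\psi_s\ra-\int_{t'}^t\!\iint F\,k(w-v)\cdot\nabla\psi_s(w)\Big|\le\e_*Lm_t^2t,\label{heavy}\\
|\la f_t-f_0,\vp\ra|+|\la g_t-g_0,\vp\ra|\le CL\big(m_t^2t+m_t\sqrt{t\,\cI(t)}\big).\label{crude}
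\end{gather}
\end{prop}

\begin{proof}
After symmetrization in $(v,w)$, the terms containing $\kappa_i$ are at most $C\kappa_iLm_t^2t$, by Lemma \ref{kern}(i). The term $R_\e$ contributes at most $C\e^{\nu-1}Lm_t^2t$. This gives \eqref{heavy}. Adding the two equations in \eqref{be} and using Lemma \ref{kern}(iv) gives \eqref{tot}.

The bound \eqref{crude} for $g$ follows from \eqref{heavy}, Lemma \ref{close} with $\delta=\infty$, and Lemma \ref{kern}(ii). The bound for $f=\mu-g$ then follows from \eqref{tot}.
\end{proof}

\section{Construction of the initial data}\label{data}

\subsection{One stage}
A smooth function $h\ge0$ is called \emph{flat} if $|\nabla^jh|\le C_\delta h^{1-\delta}$ for $j\le3$ and all $\delta\in(0,1)$. The standard mollifier is flat. Let
$$Q_\pm=(\pm1,2,0),\qquad Q_0=(0,5,0).$$
To a finite measure $f^*$ with compact support we associate a potential, a friction field and a shear stress:
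\begin{gather*}
U(w)=\frac1p\int|v-w|^pf^*(dv),\qquad u^*=k*f^*=-\nabla U,\\
\sigma(w)=\int|v-w|^\gamma(v_1-w_1)(v_2-w_2)f^*(dv).
\end{gather*}

\begin{lem}\label{stage}
There exist an even flat function $f^*$, a point $P=(0,P_2,0)$ with $2<P_2<2.1$, and numbers $\lambda,a>0$ and $U_0<U_1<U(P)$, such that:
\begin{itemize}
\item[(a)] $f^*$ is supported in $\bigcup_iB(Q_i,a)$, and $10a\le P_2-2$;
\item[(b)] $u^*(P)=0$, the symmetric matrix $\nabla u^*(P)$ maps $e_1$ to $\lambda e_1$ and is negative definite on $\Pi$, and $U\ge U(P)$ on $\Pi$;
\item[(c)] $\{U\le U(P)\}\subset\{1<|w|<4\}$ and $U(Q_+)<U_0$; the set $Z=\{U_0\le U\le U(P)\}$ does not meet the support of $f^*$, and $P$ is the only critical point of $U$ in $Z$;
\item[(d)] $\sigma<0$ on the compact set $\{U\le U_1,\ w_1>0\}$.
\end{itemize}
\end{lem}

\begin{proof}
Consider first $f^*=\delta_{Q_+}+\delta_{Q_-}+m\delta_{Q_0}$.

For $m=0$, the only critical point of $U$ is $(0,2,0)$. There $\nabla u^*=-2\,\mathrm{diag}(1+\gamma,1,1)$, and $1+\gamma<0$. This point is the strict minimizer of $U$ on $\Pi$. Its sublevel set lies within distance $1$ of $\{Q_+,Q_-\}$. Since $p<1$, the global minimizers of $U$ are $Q_\pm$, and $|\nabla U|\to\infty$ at these points.

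For small $m>0$, the cusps at $Q_\pm$ dominate the smooth perturbation, so $Q_\pm$ remain the only global minimizers. The nondegenerate critical point moves along the second axis towards $Q_0$, to a point $P$ with $2<P_2<2.1$. It satisfies (b) and is the only critical point in a neighbourhood of its sublevel set. Fix such an $m$.

The function $\sigma$ is continuous because $p>0$, and $\sigma(Q_+)=-3m\,10^{\gamma/2}<0$. Hence (c) and (d) hold if $U(Q_+)<U_0<U_1$ and $U_1$ is close to $U(Q_+)$.

Now convolve with the standard radial mollifier of small radius $a$. The functions $U$ and $\sigma$ converge locally uniformly as $a\to0$, and $U$ converges in $C^2$ away from the three points. All the properties therefore hold for small $a$.
\end{proof}

We set
$$c_0=\frac12\Big(\frac3{|\gamma|}-2\Big)\in(0,1/2),\qquad\lambda_\pm=\lambda(1\pm c_0/10).$$
The positivity of $c_0$ is the condition $\gamma>-3/2$.

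Four small parameters will be chosen, in the order $r$, $\eta$, $\rho$, $\e_0$. Each is subject to finitely many smallness conditions depending on the previous ones. Here $r$ is a radius, $\rho$ is the mass of a heavy packet, and
$$\Lambda=\rho^{-\eta}$$
is the ratio of two successive scales. The constants in the symbols $O(r)$, $O(r^2)$ and $O(r^3)$ do not depend on $r$.

Choose smooth nonincreasing functions $\Theta_1,\Theta_2:\R\to[0,1]$ as follows.
\begin{itemize}
\item $\Theta_1=1$ below $U(P)-\lambda r^2/20$, and $\Theta_1=0$ above $U(P)-\lambda r^2/40$.
\item $\Theta_2=1$ below $U_0$, $\Theta_2=0$ above $U(P)-\lambda r^2/80$, and $\Theta_2'<0$ on $[U_1,U(P)-\lambda r^2/40]$.
\end{itemize}
By (b), the functions $\chi_i=\Theta_i(U)\mathbf 1_{w_1>0}$ are smooth.

\subsection{All stages}
Let $g^*$ and $g^+$ be the standard mollifiers of mass $1$ and radius $\rho^2$, centred at $P$ and $Q_+$ respectively. With $S_nh(v)=\Lambda^{n(3-D)}h(\Lambda^nv)$, define
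\begin{gather*}
f_0=\sum_{n\ge0}S_nf^*,\qquad g_0=\rho\sum_{n\ge0}S_ng^*,\\
f_0^N=\sum_{n=0}^NS_nf^*,\qquad g_0^N=\rho\sum_{n=0}^{N-1}S_ng^*+\rho\,S_Ng^+ .
\end{gather*}
Thus only the smallest packet of $g_0^N$ breaks the symmetry. Since $\|S_nh\|_{L^q}=\Lambda^{n(3-D-3/q)}\|h\|_{L^q}$, these data have the first two properties listed in Theorem \ref{main}.

Let $\alpha=-\gamma-D>1$. If $(f,g)$ is a weak solution and $n\in\mathbb Z$, then so is
$$t\mapsto\big(S_{-n}f_{t\Lambda^{-n\alpha}},\,S_{-n}g_{t\Lambda^{-n\alpha}}\big).$$
We call it the solution \emph{in frame $n$}. In this frame, the stages of $(f_0^N,g_0^N)$ have sizes $\Lambda^j$ and masses proportional to $\Lambda^{jD}$, for $n-N\le j\le n$. For $0\le n<N$ we introduce the core $\cC=B(0,40/\Lambda)$ and the sets
$$\cL=B(0,7/\Lambda)\cup\bigcup_{j=0}^n\bigcup_i\Lambda^jB(Q_i,2a),\qquad
\cH=\cC\cup\bigcup_{j=0}^n\Lambda^jB(P,r).$$
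They initially contain the light and the heavy particles, respectively. The next lemma says that, for $\e=0$, a single collision cannot bring a light particle near $P$.

\begin{lem}\label{shadow}
If $r$ and $1/\Lambda$ are small, then for $v\in\cL$ and $w\in\cH$, the sphere with centre $w$ passing through $v$ does not meet $B(P,4r)$.
\end{lem}

\begin{proof}
Let $y\in B(P,4r)$. If $w\in\cC$, then $|y-w|$ is close to $P_2$. On the other hand, $|v-w|$ is within $0.03$ of $0$, $\sqrt5$ or $5$, or else exceeds $\Lambda$. If $w\in B(P,r)$, then $|v-w|\ge0.9>|y-w|$.

Let now $w\in\Lambda^jB(P,r)$ with $j\ge1$. For $0\le i<j$ and $|x|\le7\Lambda^i$,
$$|x-w|=|w|-x_2+O\big((r+1/\Lambda)\Lambda^i\big).$$
Hence $|w|-|y-w|$ is close to $P_2$. If $v$ is in the core or at scale $1$, then $|w|-|v-w|$ is within $3a$ of $0$, $2$ or $5$. If $v$ is at scale $\Lambda^i$ with $1\le i<j$, this difference exceeds $\Lambda$. If $v$ is at scale $\Lambda^j$, then $\Lambda^{-j}|v-w|$ is within $0.2$ of $1$ or $3$, whereas $\Lambda^{-j}|y-w|$ is close to $P_2$. At larger scales, $|v-w|>2|y-w|$.
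\end{proof}

\section{Propagation of the asymmetry}\label{casc}

In this section, $(f,g)$ is a weak solution starting from $(f_0^N,g_0^N)$, seen in frame $n$, and $(f_0,g_0)$ denotes its initial value in that frame. Define $T$ by
$$e^{\lambda_+T}=\rho^{-1-c_0}.$$
All estimates are uniform in $n$, $N$ and the solution. We write $X\lesssim Y$ if $|X|\le\Lambda^CY$ for all small $\rho$, with an exponent $C$ \emph{independent of $\eta$}. For instance $T\lesssim1$. For $\eta$ small enough, these powers of $\Lambda$ are beaten by the fixed positive powers of $\rho$ which appear below. The symbol $o(1)$ refers to $\rho\to0$.

\subsection{A priori bounds}

\begin{lem}\label{apriori}
If $\e_0$ is small, then $m_T+\cI(T)\lesssim1$.
\end{lem}

\begin{proof}
In every frame $m_0\le C$, because $0<D<b$. By \eqref{tot} with $\vp=\omega$, we have $m_t\le C+Cm_t^2t$. By continuity, $m_{t_0}\le C$ for some fixed $t_0>0$.

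Write $f_0=f^{\rm in}+f^{\rm out}$, where $f^{\rm out}$ gathers the stages of size at least $1$. Put $h=f^{\rm out}+\la v\ra^{-4}$. On a stage of size $R$, we have $h=R^{D-3}(f^*(v/R)+R^{3-D}\la v\ra^{-4})$, and the second summand is of order $R^{-1-D}$. Since $f^*$ is flat, it follows that $\|\log h\|\le C$.

From $f\log f\ge f\log h+f-h$ and the conservation of mass,
$$\int f_0\log f_0-\int f_t\log f_t\le\int f^{\rm in}\log\big(f^{\rm in}\la v\ra^4\big)+\int\la v\ra^{-4}+\la f_0-f_t,\log h\ra .$$
The first term on the right is at most $C\sum_{j\ge1}j\Lambda^{-jD}\log\Lambda\le C$. By \eqref{crude}, the right side at $t=t_0$ is at most $C(1+\sqrt{\cI(t_0)})$.

The same argument applies to $g$, with a constant depending on $\rho$. In $H$, this constant is divided by $M$. For small $\e_0$, the entropy inequality therefore gives $\cI(t_0)\le C(1+\sqrt{\cI(t_0)})$, so that $\cI(t_0)\le C$.

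We apply these two bounds in frame $n-1$. Since $t_0\Lambda^\alpha\ge T$, we obtain $m_T+\cI(T)\le C\Lambda^D$ in frame $n$.
\end{proof}

From now on, every test function has a norm bounded in terms of $\rho$, uniformly in $n$ and $N$. By Lemma \ref{apriori}, we can choose $\e_0$ so that the terms containing $\e$ or $\e_*$ in Lemma \ref{close}, \eqref{tot} and \eqref{heavy} are at most $\rho^{10}$. We omit these terms.

Let $\zeta_0$ be a smooth cutoff, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. The regular part of the friction field is
$$u_t(w)=\int\big(1-\zeta(v,w)\big)k(w-v)f_t(v)\,dv,\qquad\zeta(v,w)=\zeta_0\Big(\frac{|v-w|}{r|w|}\Big).$$

\begin{lem}\label{transp}
Let $t'\le t\le T$ and $\rho^3\le Y\le\rho^{3/2}$. Assume that, for $s\le t$, the gradient $\nabla\psi_s$ is supported in $\{|w|\ge1/\Lambda\}$ and
$$|\nabla\psi_s|\lesssim1,\qquad\iint\zeta\,F\,|\nabla\psi_s(w)|\lesssim Y.$$
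Then
$$\la g_t,\psi_t\ra-\la g_{t'},\psi_{t'}\ra-\int_{t'}^t\la g_s,\partial_s\psi_s+u_s\cdot\nabla\psi_s\ra\,ds\lesssim Y^{1/|\gamma|}.$$
\end{lem}

\begin{proof}
By \eqref{heavy}, we have to bound the integral of $\zeta Fk(z)\cdot\nabla\psi_s(w)$. Let $\delta=Y^{1/|\gamma|}\le\rho$. The region $|z|\ge\delta$ contributes $\lesssim\delta^{\gamma+1}Y=\delta$. In the region $|z|<\delta$ we have $\zeta=1$, and Lemmas \ref{close} and \ref{apriori} give a contribution $\lesssim(\delta^pY)^{1/2}=\delta$.
\end{proof}

\subsection{Concentration of the heavy packet}
Let $0\le n<N$. Define $X$ by $X_t'=u_t(X_t)$ and $X_0=P$, and let
$$\tau=\min\big(T,\ \inf\{t:|X_t-P|=r/2\}\big).$$
We introduce a functional which measures both the spread of the packet around $X_t$ and the heavy mass outside $\cH$.

Let $\Psi_0$ be smooth, concave and nondecreasing, with $\Psi_0(0)=0$ and $\Psi_0=1$ on $[r/2,\infty)$. Let $\Psi_1$ be flat and nondecreasing, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. For small $\rho$, flatness gives
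\begin{equation}\label{flat}
\Psi_1'\le\Lambda^{1/2}\Psi_1+\rho^{10}.
\end{equation}
For $t\le\tau$ we put $W_t=\la g_t,\psi_t\ra$, where
$$\psi_t(w)=\Psi_0\Big(\sqrt{|w-X_t|^2+\rho^4}\Big)\,\Psi_1\Big(\frac{\Lambda|w|}{40}\Big)\prod_{j=1}^n\Psi_1\Big(\frac{|\Lambda^{-j}w-P|}{r}\Big).$$
Then $\psi_t=1$ outside $\cH$, and at each point at most one factor differs from $1$.

We call a point $w$ \emph{empty} if $|w|\ge1/\Lambda$ and $B(w,r|w|)$ does not meet the support of $f_0$. Summing over the stages gives $|k*f_0(w)|\le C|w|^{D+\gamma+1}$ at such points.

\begin{prop}\label{conf}
For $t\le\tau$, we have $\la g_t,\omega\ra\le\Lambda\rho$ and
\begin{gather}
W_t\lesssim\rho^{2+2c_0}e^{\lambda_+t}\le\rho^{1+c_0},\label{W}\\
\la f_t-f_0,\vp\ra\lesssim\rho\,\big(\|\vp\|+\sup|\vp|/\omega\big).\label{frozen}
\end{gather}
At every empty point $w$,
\begin{equation}\label{empty}
|u_t-k*f_0|(w)+|\nabla(u_t-k*f_0)|(w)\lesssim\rho,\qquad\la f_t,\zeta(\cdot,w)\ra\lesssim\rho\la w\ra^b.
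\end{equation}
Moreover,
\begin{equation}\label{masses}
\int_\cC g_t\le(1+o(1))\rho\Lambda^{-D},\qquad\int_{B(X_t,r^2)}g_t\ge(1-1/\Lambda)\rho .
\end{equation}
\end{prop}

\begin{proof}
Initially $\la g_0,\omega\ra\le C\rho$ and $W_0\le C\rho^3$. We argue by continuity. Let $t\le\tau$, and assume that
\begin{equation}\label{boot}
\la g_s,\omega\ra\le\Lambda\rho,\qquad W_s\le\rho^2e^{\lambda_+s}\qquad\text{for }s\le t.
\end{equation}
We prove the stated estimates on $[0,t]$ and improve both bounds in \eqref{boot}. Put $\bar W=\max(\rho^2,\sup_{s\le t}W_s)$, so that $\bar W\le\rho^2e^{\lambda_+t}\le\rho^{1/2}$.

\emph{Step 1. The light species is almost frozen.}
By \eqref{tot} and \eqref{boot}, $\la\mu_t-\mu_0,\vp\ra\lesssim\rho\|\vp\|$. Subtracting $\la g_t-g_0,\vp\ra$ gives \eqref{frozen}. We obtain \eqref{empty} by applying \eqref{frozen} to $(1-\zeta(\cdot,w))k(w-\cdot)$, to its derivatives in $w$, and to $\omega(w)\zeta(\cdot,w)$.

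Next we take for $\vp$ the product of $\omega$ with a cutoff which vanishes on the support of $f_0$ and equals $1$ outside $\cL$. This gives
\begin{equation}\label{stray}
\la f_t,\omega\mathbf 1_{\cL^c}\ra\lesssim\rho .
\end{equation}
On $B(P,r)$, the stages of size different from $1$ contribute $O(\Lambda^{-D}+\Lambda^{D+\gamma+1})$ to $k*f_0$ and to its gradient. Hence
\begin{equation}\label{nearP}
u_t=u^*+o(1)\quad\text{in }C^1(B(P,r)).
\end{equation}

\emph{Step 2. Little heavy mass crosses the empty regions.}
Let $\vp$ be bounded, with $|\nabla\vp|\lesssim\la w\ra^{-1}$, and suppose that the support of $\nabla\vp$ consists of empty points outside $\cH$. The heavy mass on this support is at most $\bar W$, and $|u_s|\lesssim1$ there. By \eqref{empty}, Lemma \ref{transp} applies with $Y=\rho\bar W\le\bar W^{3/2}$. Since $|\gamma|<3/2$, we get
\begin{equation}\label{slow}
\la g_t-g_0,\vp\ra\lesssim\bar W .
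\end{equation}

\emph{Step 3. The light mass near $P$ is of second order.}
Let $\vp_P$ be a cutoff equal to $1$ on $B(P,3r)$ and supported in $B(P,4r)$. We have $\nabla\vp_P=0$ on $\cH$, and $A_1\vp_P=0$ on $\cL\times\cH$ by Lemma \ref{shadow}. So $K_{\vp_P}$ vanishes on $\cL\times\cH$.

In \eqref{tot}, the pairs with $v\notin\cL$ contribute $\lesssim\rho^2$, by \eqref{stray} and \eqref{boot}. The pairs with $w\notin\cH$ contribute $\lesssim\bar W$. Subtracting \eqref{slow} and using $\la f_0,\vp_P\ra=0$, we find
\begin{equation}\label{second}
\int_{B(P,3r)}f_t\lesssim\bar W\le\rho^2e^{\lambda_+t}.
\end{equation}

\emph{Step 4. Proof of \eqref{W}.}
We claim that
\begin{equation}\label{super}
\partial_s\psi_s+u_s\cdot\nabla\psi_s\le\lambda_+\psi_s+\rho^9\omega .
\end{equation}
On $B(P,r)$, \eqref{nearP} and Lemma \ref{stage}(b) give, for small $r$,
$$(u_s(w)-u_s(X_s))\cdot(w-X_s)\le\lambda_+|w-X_s|^2.$$
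The claim follows there, because $x\Psi_0'(x)\le\Psi_0(x)$.

On $\{20/\Lambda\le|w|\le40/\Lambda\}$, the stages of size at most $1/\Lambda$ pull inwards, and the others create a bounded field. Thus $w\cdot u_s(w)\le-c\Lambda^{-D-p}+C/\Lambda<0$, and $u_s\cdot\nabla\psi_s\le0$.

On $\Lambda^jB(P,r)$ with $j\ge1$, we have $|u_s|\le C$. Also $|\nabla\psi_s|\le C\Lambda^{-j}(\Lambda^{1/2}\psi_s+\rho^{10})$ by \eqref{flat}. This proves \eqref{super}.

We now bound $\iint\zeta F|\nabla\psi_s(w)|$. If $w\in B(P,r)$, then $\zeta(\cdot,w)$ is supported in $B(P,3r)$ and $|\nabla\psi_s|\le C$. These $w$ contribute $\lesssim\rho\bar W$ by \eqref{second}. The other points of the support of $\nabla\psi_s$ are empty. By \eqref{empty} and \eqref{flat}, they contribute $\lesssim\rho(W_s+\rho^{10})$.

Lemma \ref{transp} thus applies with $Y=\rho^3e^{\lambda_+t}$. Since $3/|\gamma|=2+2c_0$,
$$W_t\le\lambda_+\int_0^tW_s\,ds+\Lambda^C\rho^{2+2c_0}e^{\lambda_+t/|\gamma|}.$$
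The same holds at all earlier times, and Gronwall's lemma gives \eqref{W}. This improves the second bound in \eqref{boot}.

\emph{Step 5. Conclusion.}
The right side of \eqref{slow} is now $\lesssim\rho^{1+c_0}$. Apply \eqref{slow} to a radial function which equals $1$ for $|w|\le10$, decreases from $\Lambda^{-jb}$ to $\Lambda^{-(j+1)b}$ on $\{10\Lambda^j\le|w|\le20\Lambda^j\}$ for each $j\ge0$, and is locally constant elsewhere. This function lies between $c\Lambda^{-b}\omega$ and $C\omega$. Hence $\la g_t,\omega\ra\le C\Lambda^b\rho$, which improves the first bound in \eqref{boot}.

Taking in \eqref{slow} a cutoff equal to $1$ on $\cC$ and supported in $2\cC$ gives the first bound in \eqref{masses}. For the second, take $\vp_P$ and note that $\psi_t\ge c$ on $B(P,4r)\setminus B(X_t,r^2)$.
\end{proof}

We deduce some information on $X$. Let $x_t$ be the first coordinate of $X_t$, and $\bar X_t$ its projection on $\Pi$. By \eqref{nearP},
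$$\bar X_t'=\nabla u^*(P)(\bar X_t-P)+O(r^2).$$
Since $\nabla u^*(P)$ is negative definite on $\Pi$, this gives
\begin{equation}\label{transv}
\bar X_t-P=O(r^2).
\end{equation}
Also $x_t'=\ell_tx_t+u_t(\bar X_t)\cdot e_1$ for some $\ell_t\in[\lambda_-,\lambda_+]$. As $f_0$ is even, \eqref{empty} gives an exponent $C_1$, independent of $\eta$, such that
\begin{equation}\label{C1}
|u_t(\bar X_t)\cdot e_1|\le\Lambda^{C_1}\rho,\qquad\text{and hence}\qquad x_t\lesssim\rho\,e^{\lambda_+t}.
\end{equation}
Define $t_1$ by $e^{\lambda_-t_1}=\Lambda^{C_1+2}$. Then $e^{\lambda_+t_1}\lesssim1$, so \eqref{transv} and \eqref{C1} imply that $1\le t_1<\tau$.

\subsection{Transmission from one stage to the next}
Let $\check\chi_1$ be the reflection of $\chi_1$. For $0\le n\le N$ consider the following property.

\smallskip
\noindent{\bf(R$_n$)} \emph{In frame $n$, there is $t\in[0,T]$ with $\la g_t,\chi_1\ra\ge(1-1/\Lambda)\rho$ and $\la g_t,\check\chi_1\ra\le\rho/\Lambda$.}
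\smallskip

\begin{prop}\label{signal}
Let $0\le n<N$ and assume {\bf(R$_{n+1}$)}. Then, in frame $n$, for all $t\le t_1$ and $y\in\Pi\cap B(P,r)$,
$$u_t(y)\cdot e_1\ge\rho\Lambda^{-2D-p}\big(ct-o(1)\big).$$
\end{prop}

\begin{proof}
Let $G=\rho\Lambda^{-D}$ be the mass of the packet of size $1/\Lambda$. Let $\cW=\Lambda^{-1}\{U\le U_1,\ w_1>0\}$ be its right well.

\emph{Step 1. This packet stays in $\cW$.}
By Lemma \ref{stage}(c), the points of $\Lambda^{-1}Z$ are empty if $r$ is small. On this set, \eqref{empty} gives
$$u_s(w)=\Lambda^{\alpha-1}\big(u^*(\Lambda w)+o(1)\big).$$
Since $|\nabla U|\ge c$ on the support of $\nabla\chi_i$,
$$u_s\cdot\nabla[\chi_i(\Lambda\,\cdot)]\ge c\Lambda^\alpha|\Theta_i'(U(\Lambda w))|\mathbf 1_{w_1>0}\qquad(i=1,2).$$
Lemma \ref{transp} applies to $\chi_i(\Lambda\,\cdot)$ with $Y=\rho^2$, and its error is $\lesssim\rho^{4/3}$.

For $i=1$, {\bf(R$_{n+1}$)} then yields $\la g_s,\chi_1(\Lambda\,\cdot)\ra\ge(1-o(1))G$ for $s\in[T\Lambda^{-\alpha},t_1]$. For $i=2$, \eqref{masses} shows that the mass of $\{\chi_1(\Lambda\,\cdot)>0\}\setminus\cW$, integrated over $[0,t_1]$, is at most $C\Lambda^{-\alpha}G$. Using \eqref{masses} once more,
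\begin{equation}\label{well}
\int_0^t\!\int_\cW g_s\ge G\big(t-o(1)(1+t)\big),\qquad\int_0^t\!\int_{\cC\setminus\cW}g_s\le o(1)(1+t)G .
\end{equation}

\emph{Step 2. The larger packets are still near $\Pi$.}
For $s\le t_1$, \eqref{W} and \eqref{C1} give $\int_{B(P,r)}|w_1|g_s\lesssim\rho^2$. The same estimate holds in the frames $n-j$, $1\le j\le n$, where the elapsed time is shorter. Since $D+\gamma+1<0$, we may sum over $j$. Hence, for $s\le t_1$,
\begin{equation}\label{plane}
\int_{\cH\setminus\cC}\la w\ra^\gamma|w_1|g_s+\int_{\cH^c}g_s\lesssim\rho^2 .
\end{equation}

\emph{Step 3. Reduction to the core.}
We have $u_t(y)\cdot e_1=\la f_t,\Phi\ra$ for the odd function
$$\Phi(v)=\big(1-\zeta(v,y)\big)|v-y|^\gamma v_1 .$$
It satisfies $\|\Phi\|\le C$, $|\Phi(v)|\le C\la v\ra^\gamma|v_1|$ and $\la f_0,\Phi\ra=0$. By \eqref{masses} and \eqref{plane}, $|\la g_s,\Phi\ra|\le CG/\Lambda$. So \eqref{tot} gives
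$$u_t(y)\cdot e_1=\int_0^t\!\iint F\,K_\Phi+O(G/\Lambda).$$

The kernel $K_\Phi$ is odd under the simultaneous reflection of $v$ and $w$. Let $R=\rho^{-c'}$, with $c'>0$ small and independent of $\eta$. Cut $K_\Phi$ off radially at $|(v,w)|\approx R$, and then mollify at scale $\rho^{1/10}$. The resulting function $\tilde K$ is odd. By Lemma \ref{kern},
$$|K_\Phi-\tilde K|\le C\big(R^{b-b_0}+R^2\rho^{p/10}\big)\omega(v)\omega(w)\le\rho^{c_1}\omega(v)\omega(w),$$
for some $c_1\in(0,1/2)$ independent of $\eta$. The derivatives of $\tilde K$ of order at most $3$ are $O(\rho^{-3/10})$. For small $c'$, they are therefore bounded by $\rho^{-1/2}\la v\ra^{-3}\la w\ra^{-2}$.

We replace $K_\Phi$ by $\tilde K$, at a cost $\lesssim\rho^{1+c_1}$. We then replace $f_s$ by $f_0$, at a cost $\lesssim\rho^{3/2}$ by \eqref{frozen}. The function $w\mapsto\la f_0,\tilde K(\cdot,w)\ra$ is odd, hence $\lesssim\rho^{-1/2}\la w\ra^\gamma|w_1|$. By \eqref{plane}, the points $w\notin\cC$ contribute $\lesssim\rho^{3/2}$. Returning to $K_\Phi$, we obtain
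\begin{equation}\label{red}
u_t(y)\cdot e_1=\int_0^t\!\int_\cC J\,g_s+O(G/\Lambda),\qquad J(w)=\la f_0,K_\Phi(\cdot,w)\ra .
\end{equation}

\emph{Step 4. Computation of $J$ on $\cC$.}
For $|v|\ge2$ and $w\in\cC$, the sphere with centre $w$ through $v$ stays at distance of order $|v|$ from the origin. It follows that $|\nabla_wK_\Phi(v,w)|\le C|v|^{\gamma+1}$. The stages of size at least $1$ thus contribute to $J$ an odd function with bounded gradient, that is $O(1/\Lambda)$.

For $v,w\in\cC$, we expand $\Phi$ at the origin. Its linear part does not contribute to $K_\Phi$. Its quadratic part is
$$h(v)=|\gamma||y|^{\gamma-2}\,v_1(y_2v_2+y_3v_3),$$
and the remainder contributes $O(|z|^p/\Lambda)$. Since $h$ is harmonic, the mean of $h(z')$ over $\xi$ is $(1-\frac32\sin^2\theta)h(z)$. In $K_h$, the terms containing $\nabla h(w)$ cancel. Therefore
$$K_h(v,w)=-\beta_2|z|^\gamma h(z),\qquad\beta_2=\frac32\int\sin^2\theta\,\beta(d\theta)>0 .$$
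The stages of size at most $\Lambda^{-2}$ contribute $O(\Lambda^{-2D-p})$ to $J$. Recalling that $D+p<1$ and $y=P+O(r)$, we get
$$J(w)=\Lambda^{-D-p}\Big(-\beta_2|\gamma|P_2^{\gamma-1}\sigma(\Lambda w)+O(r)+o(1)\Big).$$
By Lemma \ref{stage}(d), for small $r$ we have $J\ge c\Lambda^{-D-p}$ on $\cW$. Also $|J|\le C\Lambda^{-D-p}$ on $\cC$. We insert these bounds and \eqref{well} in \eqref{red}. The result follows, since $G/\Lambda=o(1)G\Lambda^{-D-p}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\emph{Step 1.} We prove {\bf(R$_n$)} by descending induction on $n$. Property {\bf(R$_N$)} holds with $t=0$, since $\chi_1=1$ near $Q_+$.

Assume {\bf(R$_{n+1}$)} and work in frame $n$. With $L_t=\int_0^t\ell_s\,ds$,
$$x_t=e^{L_t}\int_0^te^{-L_s}\,u_s(\bar X_s)\cdot e_1\,ds .$$
By Proposition \ref{signal}, the integral over $[0,t_1]$ is at least $c\rho\Lambda^{-2D-p}$. By \eqref{C1} and the choice of $t_1$, the integral over $[t_1,t]$ is $O(\rho\Lambda^{-2})$. As $2D+p<2$, we get
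$$x_t\ge\rho\Lambda^{-2}e^{\lambda_-t}\qquad\text{for }t\in[t_1,\tau].$$

Now $e^{\lambda_-T}\ge\rho^{-1-c_0/2}$, so the right side exceeds $1$ at $t=T$. Hence $\tau<T$ and $x_\tau>0$, and \eqref{transv} gives $x_\tau\ge r/3$. For $w\in B(X_\tau,r^2)$, we then have $w_1>0$ and
$$U(w)\le U(P)-\lambda x_\tau^2/2+O(r^3)\le U(P)-\lambda r^2/20 .$$
Thus $\chi_1=1$ on this ball, and \eqref{masses} yields $\la g_\tau,\chi_1\ra\ge(1-1/\Lambda)\rho$. Moreover $\psi_\tau\ge c$ on the support of $\check\chi_1$, so $\la g_\tau,\check\chi_1\ra\le\rho/\Lambda$ by \eqref{W}. This is {\bf(R$_n$)}.

\emph{Step 2.} In the original variables, {\bf(R$_n$)} implies \eqref{asym} with
$$T_n=T\Lambda^{-n\alpha},\qquad\vp_n(v)=\frac{2\Lambda^{nD}}\rho\,(\chi_1-\check\chi_1)(\Lambda^nv).$$
The parameters $r,\eta,\rho,\e_0$ do not depend on $n$ or $N$. The proof is complete. \qed

\section{Application to non-uniqueness}\label{appl}

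We need existence and compactness of weak solutions. The argument is that of \cite{V}.

\begin{lem}\label{exist}
Fix $\e,\kappa_1,\kappa_2$ and $q>1$. To each nonnegative datum in $L^q\times L^q$ supported in $B(0,6)$, one can associate a weak solution so that the following holds. If the data converge in $L^q$, then a subsequence of the solutions converges narrowly, locally uniformly in time, to a weak solution starting from the limit datum.
\end{lem}

\begin{proof}
Replace $|z|^\gamma$ by $\min(|z|^\gamma,j)$, and $\beta$ by its restriction to $\{\theta>1/j\}$. The collision operators are then bounded bilinear maps on polynomially weighted $L^1$ spaces. The classical iteration of Arkeryd \cite{A} gives a global solution, which satisfies the conservation laws and the entropy inequality.

After symmetrization, the action of a collision on $\int|v|^4\mu_t$ is bounded by $C|z|^p(|v|^2+|w|^2)$. The fourth moments are thus bounded on bounded time intervals, uniformly in $j$. So are the entropies and the truncated versions of $\cI$.

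Let $\vp$ have bounded first and second derivatives, and consider a time interval of length $h\le1$. The proof of Lemma \ref{close} applies to the truncated kernels. It shows that the region $|z|<\delta\le1$ contributes at most $C\delta^{p/2}\sqrt h$ to the integrated form of \eqref{be}, uniformly in $j$. The region $|z|\ge1$ contributes at most $Ch$.

By the theorems of Ascoli and Dunford--Pettis, a subsequence converges narrowly, locally uniformly in time, and weakly in $L^1$ at each time. The tensor products converge weakly in $L^1$ too. We pass to the limit on $\{|z|>\delta\}$, and then let $\delta\to0$. The conservation laws persist by the bound on the fourth moments. The entropy inequality persists because $H$ is convex in $(f,g)$ and $\cI$ is convex in $F$.

All these bounds are uniform over bounded sets of data in $L^q$. The same argument therefore proves the second assertion.
\end{proof}

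\begin{proof}[Proof of Corollary \ref{nonu}]
Apply Lemma \ref{exist} to $(f_0^N,g_0^N)$. The limit $(f,g)$ is a weak solution starting from $(f_0,g_0)$, and it satisfies \eqref{asym} for every $n$. Since $\vp_n$ is odd, $g_t$ fails to be even at some time $t\le T_n$. The reflection of $(f,g)$ is a weak solution with the same datum, and $T_n\to0$. This proves (i).

For (ii), consider the even data $(f_0^N,\rho\sum_{n\le N}S_ng^*)$, the data $(f_0^N,g_0^N)$, and the reflections of the latter. All three sequences converge to $(f_0,g_0)$. If a continuous extension existed, all the associated solutions would converge to one pair $(f,g)$, uniformly on $[0,t]$ in $\mathcal D'$.

Fix $n$ with $T_n\le t$ and work in frame $n$. For each $N>n$, Step 1 of the proof of Theorem \ref{main} gives a time $\tau_N\le T$ at which $\la g^N,\chi_1\ra\ge(1-1/\Lambda)\rho$. On $[0,\tau_N]$, we have $x_s\ge-o(1)$, by \eqref{C1} before $t_1$ and by that step after $t_1$. The support of $\check\chi_1$ is at a positive distance from $\Pi$, so $\psi_s\ge c$ on it. By \eqref{W}, $\la g^N_s,\check\chi_1\ra\le\rho/\Lambda$ on all of $[0,\tau_N]$.

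In the limit, $\la g_s,\chi_1\ra$ reaches $\rho/2$ strictly before $\la g_s,\check\chi_1\ra$ does. The reflected sequence gives the opposite order, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{phys}]
Choose $\nu\in(\nu_s,-\gamma)$ such that $q<3/(3+\gamma+\nu)$. Then {\bf(A1-A2)} hold. By \eqref{kappa} and \eqref{ipl},
$$\kappa_1\le CM^{1-a\nu_s},\qquad\kappa_2\le CM^{(a-1)\nu_s}.$$
Since $1/\nu_s<a<1$, the numbers $\e,\kappa_1,\kappa_2$ tend to $0$ as $M\to\infty$. Corollary \ref{nonu} therefore applies for large $M$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. 196 (2022).

\bibitem{A} L. Arkeryd, \emph{On the Boltzmann equation I, II}, Arch. Rational Mech. Anal. 45 (1972).

\bibitem{CL} F.-U. Caja-Lopez, \emph{Uniqueness of bounded solutions to the fuzzy Landau and multiespecies Landau equations}, arXiv:2603.27509.

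\bibitem{DL} P. Degond, B. Lucquin-Desreux, \emph{The asymptotics of collision operators for two species of particles of disparate masses}, Math. Models Methods Appl. Sci. 6 (1996).

\bibitem{DM} L. Desvillettes, C. Mouhot, \emph{Stability and uniqueness for the spatially homogeneous Boltzmann equation with long-range interactions}, Arch. Ration. Mech. Anal. 193 (2009).

\bibitem{DGJ} T. Dong, S. Guo, J. Ji, \emph{Uniqueness for the spatially homogeneous Boltzmann equation in critical Sobolev spaces}, arXiv:2608.22579.

\bibitem{DH} M. H. Duong, Z. He, \emph{Multi-species kinetic models: GENERIC formulation and Fisher information}, arXiv:2602.09875.

\bibitem{FG} N. Fournier, H. Gu\'erin, \emph{On the uniqueness for the spatially homogeneous Boltzmann equation with a strong angular singularity}, J. Stat. Phys. 131 (2008).

\bibitem{FM} N. Fournier, C. Mouhot, \emph{On the well-posedness of the spatially homogeneous Boltzmann equation with a moderate angular singularity}, Comm. Math. Phys. 289 (2009), arXiv:math/0703283.

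\bibitem{GGN} N. Gismondi, W. Golding, M. Novack, \emph{A sharp rigidity/flexibility threshold for the isotropic Landau equation}, arXiv:2608.13758.

\bibitem{He} D. Heydecker, \emph{Kac's process with hard potentials and a moderate angular singularity}, arXiv:2008.12943.

\bibitem{ISV} C. Imbert, L. Silvestre, C. Villani, \emph{On the monotonicity of the Fisher information for the Boltzmann equation}, arXiv:2409.01183.

\bibitem{JS} H. Jia, V. \v Sver\'ak, \emph{Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. 268 (2015).

\bibitem{LW} X. Lu, B. Wennberg, \emph{Solutions with increasing energy for the spatially homogeneous Boltzmann equation}, Nonlinear Anal. Real World Appl. 3 (2002).

\bibitem{O} OpenAI, \emph{Nonuniqueness for the periodic hard-sphere Boltzmann equation}, preprint (2026), github.com/openai/math.

\bibitem{P} S. Palasek, \emph{Non-uniqueness in the Leray--Hopf class for a dyadic Navier--Stokes model}, preprint (2024).

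\bibitem{T} H. Tanaka, \emph{Probabilistic treatment of the Boltzmann equation of Maxwellian molecules}, Z. Wahrsch. Verw. Gebiete 46 (1978).

\bibitem{TV} G. Toscani, C. Villani, \emph{Probability metrics and uniqueness of the solution to the Boltzmann equation for a Maxwell gas}, J. Stat. Phys. 94 (1999).

\bibitem{V} C. Villani, \emph{On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations}, Arch. Rational Mech. Anal. 143 (1998).

\bibitem{W} B. Wennberg, \emph{An example of nonuniqueness for solutions to the homogeneous Boltzmann equation}, J. Stat. Phys. 95 (1999).

\bibitem{X} L. Xu, \emph{Uniqueness and propagation of chaos for the Boltzmann equation with moderately soft potentials}, arXiv:1605.09220.

\end{thebibliography}

\end{document}
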